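\documentclass{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newcommand{\TT}{\mathcal{T}}
\newcommand{\AM}{\mathcal{AM}}
\newcommand{\ET}{\mathcal{ET}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\MCG}{\mathcal{MCG}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\area}{\mathrm{area}}
\newcommand{\len}{\mathrm{length}}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{A uniform combinatorial model for the Teichm\"uller metric}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a combinatorial formula for the Teichm\"uller distance whose only error is additive and independent of the surface. Call a triangulation \emph{efficient} if it has bounded valence and its disks satisfy a linear isoperimetric inequality. We show that the equilateral surfaces of efficient triangulations are uniformly quasidense in $\TT(S)$, and that the distance between two of them is the logarithm of the operator norm of their intersection matrix, up to a universal constant. As an application, we build locally finite graphs which are equivariantly quasiisometric to $\TT(S)$ with constants independent of $S$, and with multiplicative constant as close to $1$ as desired. No locally finite graph attains the constant $1$, and the constants for the augmented marking complex necessarily grow with the complexity of $S$. An appendix extends the formula to surfaces of infinite type and to the universal Teichm\"uller space.
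\end{abstract}

\section{Introduction}

Much of what is known about the large scale geometry of Teichm\"uller space, $\TT(S)$, was learned by replacing it with a graph. The pants graph models the Weil-Petersson metric \cite{Br03}, and the marking complex models the mapping class group, $\MCG(S)$ \cite{MM00}. For the Teichm\"uller metric $d_\TT$, Rafi \cite{Raf07} found a coarse distance formula. Durham \cite{Dur16} and, independently, Eskin-Masur-Rafi \cite{EMR17} then attached horoballs to the marking complex to obtain the \emph{augmented marking complex}, $\AM(S)$. The main theorem of \cite{Dur16} says that this locally finite graph is equivariantly quasiisometric to $(\TT(S),d_\TT)$. That comparison has a multiplicative error, and its constants depend on $S$ in an unspecified way.

Our goal is to remove both the multiplicative error and the dependence on $S$. To do so, we replace markings with triangulations. Let $S=\Sigma\setminus P$, where $\Sigma$ is a closed, connected, oriented surface of genus $g$, the set $P$ is finite, and $\xi(S)=3g-3+|P|\geq1$. A \emph{triangulation of $S$} is a simplicial triangulation $T$ of $\Sigma$, with any number of vertices, whose edges miss $P$ and whose triangles contain at most one puncture each. We consider it up to isotopy in $S$. Making every triangle equilateral, with the punctures at the centers, gives a point $X_T\in\TT(S)$, and the map $T\mapsto X_T$ is $\MCG(S)$-equivariant.

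\begin{definition}[Efficient triangulations]\label{def:efficient}
A triangulation $T$ is \emph{$k$-efficient} if:
\begin{itemize}
\item[(E1)] every vertex has valence at most $k$;
\item[(E2)] whenever a simple closed curve transverse to $T$ crosses edges $n$ times and bounds a disk with at most one puncture, that disk contains at most $kn$ vertices.
\end{itemize}
\end{definition}

Condition (E2) forbids needless subdivision. It permits long thin tubes, which take the place of the horoballs of $\AM(S)$.

When $T$ and $T'$ are drawn transversely, their \emph{intersection matrix} $I(T,T')$ has the entry $|e\cap e'|$ for each edge $e$ of $T$ and each edge $e'$ of $T'$. Set
\[\langle T,T'\rangle=\min\|I(T,T')\|,\]
where the minimum is over transverse representatives of the two isotopy classes and $\|\cdot\|$ is the $\ell^2$ operator norm.

\begin{theorem}[Main Theorem]\label{thm:main}
There is a universal constant $k_0$, and for each $k\geq k_0$ a constant $C$ depending only on $k$, such that the following hold for every $S$.
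\begin{enumerate}
\item Any two $k$-efficient triangulations $T,T'$ of $S$ satisfy
\[\big|\,d_\TT(X_T,X_{T'})-\log\langle T,T'\rangle\,\big|\leq C.\]
\item Every point of $\TT(S)$ is within $C$ of $X_T$ for some $k$-efficient $T$.
\end{enumerate}
\end{theorem}

We say \emph{efficient} for $k_0$-efficient, and from now on $C$ denotes the universal constant $C(k_0)$. Let $\ET_r(S)$ be the graph whose vertices are the efficient triangulations, with an edge whenever $\log\langle T,T'\rangle\leq r$, and let $d_r$ be its path metric.

\begin{theorem}[Uniform models]\label{thm:graphs}
\leavevmode
\begin{enumerate}
\item For every $r>3C$ and every $S$, the graph $\ET_r(S)$ is connected and locally finite, and
\[(r-3C)\big(d_r(T,T')-1\big)\leq d_\TT(X_T,X_{T'})\leq(r+C)\,d_r(T,T').\]
\item There is a locally finite graph $\FF_0(S)$, whose edges are simultaneous flips and insertions and deletions of vertices, which is $\MCG(S)$-equivariantly quasiisometric to $\TT(S)$ with universal constants.
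\end{enumerate}
\end{theorem}

If we give the edges of $\ET_r(S)$ length $r$, then (1) is an equivariant quasiisometry with multiplicative constant $1+O(1/r)$, for all surfaces at once. Any net in a geodesic space yields graphs with constants of this kind. The point is that $\ET_r(S)$ is defined by counting crossings, without reference to $\TT(S)$. The next theorem shows that the multiplicative constant cannot be lowered to $1$, and that the change of model is necessary.

\begin{theorem}[Sharpness]\label{thm:sharp}
Let $\mathcal G$ be a connected, locally finite graph with an action of $\MCG(S)$. Let $\Phi$ be a map from its vertices to $\TT(S)$ which is equivariant up to bounded error, and suppose that for some $a,a',b>0$ and all vertices $x,y$,
\[a\,d_{\mathcal G}(x,y)-b\leq d_\TT(\Phi(x),\Phi(y))\leq a'\,d_{\mathcal G}(x,y)+b.\]
Then $a'/a>1$. If $\mathcal G=\AM(S)$, then $a'/a\geq\xi(S)$.
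\end{theorem}

In Theorem \ref{thm:infinite} we extend the Main Theorem, again with universal constants, to the quasiconformal Teichm\"uller space of every hyperbolic Riemann surface. We have not tried to compute $k_0$ or $C$.

We now place these results in context. For a fixed surface, estimates with only additive error are known. Choi-Rafi \cite{CR07} showed that in the thick part, $d_\TT$ is the logarithm of the intersection number of short markings. Lenzhen-Rafi-Tao \cite{LRT12} gave estimates in terms of short markings and their lengths which also hold in the thin part. In both cases the error depends on $S$. The dependence on $S$ has been studied by Rafi-Tao \cite{RT13}, who used simultaneous Whitehead moves to find the order of growth of the diameter of the thick part of moduli space. Recently Abadie \cite{Aba26} gave an explicit quasiisometry from the flip graph to the thick part, with a quasidensity constant linear in $g+|P|$. Simultaneous flips were further developed in \cite{DP18,FP20,PS22}.

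The approximation of Riemann surfaces by triangulations of bounded valence, uniformly in the genus, is due in the thick case to Fletcher-Kahn-Markovic \cite{FKM13}; see also \cite{Vas21}. Part (2) of the Main Theorem is a variation on this idea. The norm of an intersection matrix appears in Thurston's construction of pseudo-Anosov maps \cite{Thu88}. Our upper bound for $d_\TT$ combines the duality behind Minsky's inequality \cite{Min93} with the familiar comparison between extremal length and $\ell^2$ energy on graphs; compare \cite{Thu19}.

The main difficulty is the opposite bound. Given a $K$-quasiconformal map $f:X_T\to X_{T'}$, we must find one drawing of $T$ and $T'$ for which $\|Iy\|$ is at most of order $\sqrt K\|y\|$ for all $y$ simultaneously. We redraw each edge of $f(T)$ along Poincar\'e geodesics of the images of small disks, in the spirit of the Gehring-Hayman theorem \cite{GH62}. Efficiency of $T'$ controls these geodesics, and efficiency of $T$ prevents too many vertices from landing in one place.

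The paper is organized as follows. Section 2 collects background. In Section 3 we redraw and construct triangulations, and in Section 4 we derive the analytic consequences of efficiency. Section 5 proves the distance formula, Section 6 builds the quasiisometries, and Section 7 proves Theorem \ref{thm:sharp}. The Appendix treats surfaces of infinite type.

\section{Preliminaries}

\subsection{Notation}

We write $A\lesssim B$ if $A\leq cB$ for a constant $c$ depending only on $k$. No such constant depends on $S$. A disk in $S$ contains no punctures, while a disk in $\Sigma$ may contain some.

For the sake of the Appendix, Sections 3 and 4, Lemma \ref{lem:push} and Proposition \ref{prop:upper} also allow $\Sigma$ to be noncompact, with $P=\emptyset$ and $T$ locally finite. We call this the \emph{open case}.

\subsection{Extremal length}

The Teichm\"uller distance is $d_\TT(X,Y)=\frac12\log K$, where $K$ is the least dilatation of a quasiconformal map $X\to Y$ compatible with the markings. The extremal length $\Ext_X(\alpha)$ of an essential simple closed curve is the reciprocal of the largest modulus of an annulus in $X$ with core $\alpha$. Extremal length and intersection number extend continuously to measured foliations, among which weighted curves are dense \cite{Ker80}.

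\begin{lemma}\label{lem:duality}
If $i(\alpha,\beta)\leq\Lambda\sqrt{\Ext_X(\alpha)\Ext_Y(\beta)}$ for all essential simple closed curves $\alpha,\beta$, then $d_\TT(X,Y)\leq\log\Lambda$.
\end{lemma}

\begin{proof}
The hypothesis extends to measured foliations. Let $d=d_\TT(X,Y)$. In natural coordinates for a unit area quadratic differential on $X$, the Teichm\"uller map is $(x,y)\mapsto(e^dx,e^{-d}y)$. The foliations $F=|dy|$ and $F'=|dx|$ satisfy $i(F,F')=1$, $\Ext_X(F)=1$ and $\Ext_Y(F')=e^{-2d}$. Thus $1\leq\Lambda e^{-d}$.
\end{proof}

\subsection{Two quoted results}

The first is a consequence of Gr\"otzsch's extremal problem; see \cite[Theorem 5.1]{EMM04}.

\begin{theorem}\label{thm:distortion}
A $K$-quasiconformal homeomorphism $f$ between Riemann surfaces conformally equivalent to $\DD$ satisfies $d(f(x),f(y))\leq K(d(x,y)+\log4)$ in their Poincar\'e metrics.
\end{theorem}

The second is the standard triangulation theorem for bounded geometry. We use the formulation of \cite{Bow}; see also \cite{BDG18} for the compact case.

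\begin{theorem}\label{thm:bounded}
For all $\kappa,\iota>0$ there is an $L$ with the following property. Every complete Riemannian surface with curvature in $[-\kappa,\kappa]$ and injectivity radius at least $\iota$ is $L$-bilipschitz homeomorphic to a simplicial surface made of unit equilateral triangles and having valence at most $L$.
\end{theorem}

\section{Construction of efficient triangulations}

\subsection{The equilateral metric}

Let $T$ satisfy (E1). Write $|T|$ for $\Sigma$ with the metric in which all triangles are unit equilateral and the punctures are at centers, so that $X_T$ is the Riemann surface $|T|\setminus P$. Lengths, areas, diameters and balls $B(z,r)$ refer to this metric unless we say otherwise.

The ball of radius $\sqrt3/2$ about a vertex is a Euclidean cone with angle between $\pi$ and $k\pi/3$. It is bilipschitz to a round disk, with a constant depending only on $k$. We call these balls \emph{charts}. Every ball of radius $1/4$ lies in a chart.

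For $r\leq1/4$, the open $r$-neighborhood $N_r(e)$ of an edge $e$ is a disk containing no puncture and no third vertex. We set
\[N(e)=N_{1/10}(e),\qquad\delta=1/100.\]

\subsection{Nearby copies}

A \emph{nearby copy} of $T$ is an embedded copy $\hat T$ of its 1-skeleton in which each vertex $v$ is replaced by a point of $B(v,1/10)$ and each edge $e$ by an arc $\hat e\subset N(e)$.

\begin{lemma}\label{lem:nearby}
A nearby copy is the image of the 1-skeleton of $T$ under a homeomorphism $h$ of $\Sigma$ which fixes $P$ and maps each triangle into its own $1/10$-neighborhood. If $\Sigma$ is closed, then $h$ is isotopic to the identity relative to $P$.
\end{lemma}

\begin{proof}
Let $\Delta$ be a triangle. The copy of $\partial\Delta$ is a Jordan curve in the annulus $N_{1/10}(\partial\Delta)$, and it is homotopic there to $\partial\Delta$. So it bounds a disk $\hat\Delta\subset N_{1/10}(\Delta)$ containing the center of $\Delta$. Extend the identification of 1-skeleta by orientation preserving homeomorphisms $\Delta\to\hat\Delta$ fixing the centers.

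The resulting map $h$ is proper. It has degree one, because the center of a triangle has exactly one preimage. Hence every point off $\hat T$ lies in exactly one $\hat\Delta$. It follows that the interiors of the $\hat\Delta$ are disjoint from each other and from $\hat T$, and that $h$ is a homeomorphism.

On the 1-skeleton, which carries $\pi_1(S)$, the map $h$ is homotopic in $S$ to the inclusion. So $h|_S$ is homotopic, and hence isotopic, to the identity \cite[Chapter 1]{FM12}.
\end{proof}

The next lemma converts metric bounds into bounds on crossings.

\begin{lemma}[Snapping]\label{lem:snap}
Let $T$ satisfy (E1), and let $G\subset S$ be a locally finite embedded graph whose edges are piecewise smooth and have diameter at most $\delta$. Then $T$ has a nearby copy, transverse to $G$, each edge of which crosses each edge of $G$ at most $2k+1$ times.
\end{lemma}

\begin{proof}
Call an arc \emph{economical} if it is transverse to $G$ and crosses each edge of $G$ at most once. Any path $\gamma$ transverse to $G$ can be replaced by an economical arc with the same endpoints in the $2\delta$-neighborhood of $\gamma$. Indeed, take the edges crossed by $\gamma$ one at a time. Replace the part of the current path between its first and last crossing with that edge by a path running alongside the edge. This leaves at most one crossing with that edge and creates no other crossings. At the end, erase loops.

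For each vertex $v$, choose $\hat v\notin G$ very close to $v$. For an edge $e=ab$, let $e^\circ$ be the part of $e$ at distance at least $1/20$ from both ends. Applying the previous paragraph to a small perturbation of $e^\circ$ gives an economical arc $\beta_e$ in its $2\delta$-neighborhood. The segments $e^\circ$ are at least $1/20$ apart, so the $\beta_e$ are disjoint. In the same way, join $\hat a$ to the corresponding end of $\beta_e$ by an economical arc in $B(a,1/10)$. We take all these arcs in general position.

Let $H_a$ be the union of the at most $k$ arcs issuing from $\hat a$. Shorten $\beta_e$ to a subarc which runs from $H_a$ to $H_b$ and meets them only in its endpoints. Choose a tree in $H_a$ containing $\hat a$ and the ends of the shortened arcs. In a thin neighborhood of this tree, the paths from $\hat a$ to the shortened arcs can be pulled apart so that they meet only at $\hat a$. Each of them crosses each edge of $G$ at most $k$ times. Together with the shortened arcs, they form the required copy.
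\end{proof}

\subsection{Efficient triangulations are quasidense}

The following proposition proves Theorem \ref{thm:main}(2).

\begin{proposition}\label{prop:dense}
There are universal constants $k_0,K_0$ with the following property. Let $X$ be a complete hyperbolic structure on $S$, of finite area if $\Sigma$ is closed. Then there is a $k_0$-efficient triangulation $T$ of $S$ for which the identity $X\to X_T$ is $K_0$-quasiconformal.
\end{proposition}

\begin{proof}
All constants in this proof are universal. Let $\mathfrak g$ be the hyperbolic metric. Around each simple closed geodesic of length $\ell<1$, and in each cusp, there are coordinates with $\theta\in\mathbb R/\mathbb Z$ in which
\[\mathfrak g=\lambda(t)^2(d\theta^2+dt^2),\qquad\lambda=\ell/\cos(\ell t)\quad\text{or}\quad\lambda=1/t.\]
By the Collar Lemma \cite[Chapter 4]{Bus92}, the regions $\{\lambda<2\}$ are embedded and disjoint, and the injectivity radius is bounded below outside the regions $\{\lambda<1\}$.

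Fix a smooth function $\chi(x)\geq x$ which is constant for $x\leq1$ and equals $x$ for $x\geq3/2$. In each collar replace $\lambda$ by $\chi(\lambda)$. This turns $\{\lambda\leq1\}$ into a flat cylinder of fixed circumference, which we call a \emph{tube}. In the open case, do the same in the cusps. If $\Sigma$ is closed, instead modify $\mathfrak g$ on $\{\lambda<1\}$ in each cusp so that it extends to a smooth conformal metric over the puncture, using one fixed model for all cusps.

We obtain a complete conformal metric on $\Sigma$. Its curvature is bounded, because the first two derivatives of $\lambda$ are bounded where $1\leq\lambda\leq3/2$. Its injectivity radius and the distances between punctures are bounded below.

Let $L$ be given by Theorem \ref{thm:bounded} for these bounds. Scaling the metric up preserves the bounds, so we may assume that the punctures are more than $10L$ apart. We then get a bilipschitz identification of $\Sigma$ with some $|T|$ of bounded valence. After composing with a uniformly bilipschitz map supported in disjoint charts, the punctures are at the centers of distinct triangles. The identity $X\to X_T$ is uniformly quasiconformal, and:
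\begin{itemize}
\item[(a)] within $1/10$ of the 1-skeleton, hyperbolic length is at most a constant times equilateral length;
\item[(b)] outside the tubes, equilateral area is at most a constant times hyperbolic area.
\end{itemize}

It remains to check (E2). Let $\gamma$ cross edges $n$ times and bound a disk $D\subset\Sigma$ with at most one puncture. If $n=0$, then $\gamma$ lies in a triangle. So does $D$, since $S$ is not a sphere with at most two punctures, and there is nothing to prove.

Suppose $n\geq1$. In each triangle, push every arc of $\gamma$ toward the boundary, across a side of the arc which has no puncture. This isotopy fixes the vertices, and afterwards $\gamma$ has length $O(n)$ and lies within $1/10$ of the 1-skeleton. By (a), its hyperbolic length is $O(n)$. The hyperbolic area of a disk or once-punctured disk is at most the length of its boundary, as one sees by applying Stokes' theorem to $dx/y$ in $\mathbb H^2$ or $\mathbb H^2/\mathbb Z$. So $D$ has hyperbolic area $O(n)$.

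Let $R$ exceed by $1$ the equilateral diameter of every circle $\{t=\mathrm{const}\}$ in a tube. There are $O(n)$ vertices within $R$ of $\gamma$. If $v$ is any other vertex in $D$, then $B(v,R)\subset D$. Since no circle of a tube can lie in $D$, the ball $B(v,1/2)$ misses the tubes, and by (b) its hyperbolic area is bounded below. These balls are disjoint, so there are $O(n)$ such vertices.
\end{proof}

\section{Analytic consequences of efficiency}

In this section $T$ is $k$-efficient. We write $\EE(u)=\int|\nabla u|^2$ for the Dirichlet energy. It is conformally invariant, and precomposition with a $K$-quasiconformal map multiplies it by at most $K$.

\subsection{Capacity}

\begin{lemma}\label{lem:hardy}
If $u$ is continuous, has finite energy, and is compactly supported in an open disk $\Omega\subset S$, then $\int u^2\lesssim\EE(u)$.
\end{lemma}

\begin{proof}
We claim that a closed disk $D\subset S$ with smooth boundary of length $\ell$ has $\area(D)\lesssim\ell$. If $\ell$ is below a threshold depending only on $k$, then $\partial D$ bounds a disk in a chart with area $\lesssim\ell^2$ and with at most one puncture. That disk is $D$, as otherwise $S$ would be a sphere with at most one puncture.

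If $\ell$ is above the threshold, cut $\partial D$ into $\lesssim\ell$ arcs of length at most $\delta$ and apply Lemma \ref{lem:snap}. Each arc meets boundedly many of the sets $N(e)$, so the resulting copy $\hat T$ crosses $\partial D$ a total of $\lesssim\ell$ times. By Lemma \ref{lem:nearby}, $\hat T$ satisfies (E2), so it has $\lesssim\ell$ vertices in $D$. A triangle of $T$ which meets $D$ either comes within $1/10$ of $\partial D$, or has the copies of its vertices in $D$. There are $\lesssim\ell$ triangles of each kind, which proves the claim.

The rest is Cheeger's argument. By approximation we may take $u$ smooth. For almost every $t>0$, the set $\{u^2>t\}$ is covered by the disks in $\Omega$ bounded by the components of $\{u^2=t\}$. The claim and the coarea formula give
\[\int u^2\lesssim\int|\nabla(u^2)|\leq2\Big(\int u^2\Big)^{1/2}\EE(u)^{1/2}.\qedhere\]
\end{proof}

\begin{lemma}\label{lem:capacity}
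Let $u$ be as in Lemma \ref{lem:hardy}, and suppose that $u=1$ on a connected set $Z$.
\begin{enumerate}
\item The number of vertices of $T$ in $Z$ is $\lesssim1+\EE(u)$.
\item If $\diam(Z)\geq\delta/2$, then $\EE(u)\gtrsim1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A$ be a round annulus in a chart, with radii $r\gtrsim1$ and $2r$, and suppose that $Z$ meets all of its concentric circles. On almost every such circle $c$ we have $1\leq\len(c)^{-1}\int_c|u|+\int_c|\nabla u|$. Integrating over the radius and applying Cauchy-Schwarz gives
\[\int_A\big(u^2+|\nabla u|^2\big)\gtrsim1.\]
If $Z$ contains at least two vertices, this applies to the disjoint annuli $B(v,1/10)\setminus B(v,1/20)$ for all vertices $v\in Z$. If $\diam(Z)\geq\delta/2$, it applies to a small annulus centered at a point of $Z$. Both statements now follow from Lemma \ref{lem:hardy}.
\end{proof}

\subsection{Poincar\'e balls}

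\begin{lemma}\label{lem:koebe}
There is an $s\in(0,1/10)$, depending only on $k$, with the following property. Let $\Omega\subset X_T$ be a domain conformally equivalent to $\DD$, and let $U(z,r)$ denote balls in the Poincar\'e metric of $\Omega$. Then for all $z\in\Omega$,
\[\diam\,U(z,2s)\leq\delta/2\qquad\text{and}\qquad\big(\diam\,U(z,s)\big)^2\lesssim\area\,U(z,2s),\]
where diameter and area are measured in $|T|$.
\end{lemma}

\begin{proof}
There is a function compactly supported in $\Omega$ and equal to $1$ on $U(z,2s)$ whose energy depends only on $s$ and tends to $0$ with $s$. So the first bound follows from Lemma \ref{lem:capacity}(2) once $s$ is small. Fix such an $s$.

The annulus $U(z,2s)\setminus U(z,s)$ has modulus $\gtrsim1$. By the length-area inequality, some circle $\partial U(z,r)$ with $s<r<2s$ has squared length $\lesssim\area\,U(z,2s)$. The Jordan domain $U(z,r)$ lies in a chart, so its diameter is $\lesssim$ the length of its boundary.
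\end{proof}

\section{A distance formula for $\TT(S)$}

Theorem \ref{thm:main}(1) is the conjunction of the two propositions of this section.

\subsection{Distance is bounded by crossings}

This direction does not use efficiency. For an edge $e$, let $R_e$ be the union of the two triangles containing it.

\begin{lemma}[Pushing to the 1-skeleton]\label{lem:push}
There is a universal $c$ with the following property. Let $T$ be any triangulation. Let $\gamma\subset X_T$ be a smooth essential simple closed curve or a smooth properly embedded line. Then $\gamma$ is homotopic in $S$ to an edge path which traverses each edge $e$ at most $c\cdot\len(\gamma\cap R_e)$ times. The homotopy keeps each point in the triangles adjacent to one in which it starts.
\end{lemma}

\begin{proof}
In each triangle, let $O\supset O'$ be the open disks of radii $1/4$ and $1/8$ about the center. A component of $\gamma\cap O$ which meets $O'$ is a simple arc of length at least $1/4$. One of its sides in $O$ has no puncture, so we may homotope it to an arc of $\partial O$, which has length less than $2$. The curve now avoids every $O'$, and its length in each triangle has grown by a bounded factor.

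Project it to the 1-skeleton radially from the centers. This map is uniformly lipschitz outside the disks $O'$. Finally, straighten each full traversal of an edge and collapse the other excursions from vertices. Each full traversal of $e$ uses length at least $1$ in $e$.
\end{proof}

\begin{proposition}\label{prop:lower}
There is a universal $c'$ such that any two triangulations of $S$ satisfy $d_\TT(X_T,X_{T'})\leq\log\langle T,T'\rangle+c'$.
\end{proposition}

\begin{proof}
Draw $T$ and $T'$ transversely, with intersection matrix $I$. Let $\alpha$ be an essential simple closed curve. Embed $A=(\mathbb R/\mathbb Z)\times(0,m)$ conformally in $X_T$ with core $\alpha$ and $m=1/\Ext_{X_T}(\alpha)$. Let $t$ be the height function on $A$ and $\alpha_t$ its level circles. Put
\[n_e(t)=c\cdot\len(\alpha_t\cap R_e),\qquad w_e=\frac1m\int_0^mn_e(t)\,dt=\frac cm\int_{A\cap R_e}|\nabla t|.\]
Each $R_e$ has area less than $1$, and each triangle lies in three of them. By Cauchy-Schwarz,
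\[\|w\|^2\leq\frac{3c^2}{m^2}\int_A|\nabla t|^2=3c^2\,\Ext_{X_T}(\alpha).\]
Define $n'(t')$ and $w'$ in the same way for a curve $\beta$ in $X_{T'}$.

By Lemma \ref{lem:push}, $\alpha_t$ and $\beta_{t'}$ are homotopic to edge paths of $T$ and $T'$ which cross at most $n(t)^{\mathsf T}I\,n'(t')$ times. This number is therefore at least $i(\alpha,\beta)$. Averaging over $t$ and $t'$ gives
\[i(\alpha,\beta)\leq w^{\mathsf T}Iw'\leq3c^2\|I\|\sqrt{\Ext_{X_T}(\alpha)\Ext_{X_{T'}}(\beta)}.\]
Now apply Lemma \ref{lem:duality}.
\end{proof}

\subsection{Crossings are bounded by distance}

\begin{proposition}\label{prop:upper}
Let $T$ and $T'$ be $k$-efficient, and let $f:X_T\to X_{T'}$ be a $K$-quasiconformal homeomorphism. Then there are nearby copies $\hat T$ of $T$ and $\hat T'$ of $T'$, with $f(\hat T)$ transverse to $\hat T'$, such that
\[\|I(f(\hat T),\hat T')\|^2\lesssim K.\]
\end{proposition}

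\begin{proof}
\emph{Step 1: redrawing $T$.} For each vertex $v$ of $T$, let $D_v=B(v,1/10)$. For each edge $e$, let $B_e$ be the open rhombus with long diagonal $e$ and short diagonal of length $1/10$. The $D_v$ are pairwise disjoint, as are the $B_e$. If $e=ab$, then $D_a\cup B_e\cup D_b\subset N(e)$, and $B_e$ misses all other $D_v$.

Let $x_{e,a}$ be the point of $e$ at distance $1/20$ from $a$. The Poincar\'e distance from $a$ to $x_{e,a}$ in $D_a$ is $\lesssim1$, and so is the Poincar\'e distance from $x_{e,a}$ to $x_{e,b}$ in $B_e$. Theorem \ref{thm:distortion} now gives two things. First, there is a closed Poincar\'e ball $Q_a\subset f(D_a)$ about $f(a)$, of radius $\lesssim K$, which contains all the points $f(x_{e,a})$. Second, the Poincar\'e geodesic of $f(B_e)$ from $f(x_{e,a})$ to $f(x_{e,b})$ has length $\lesssim K$.

Take the subarc of this geodesic from its last point in $Q_a$ to its next point in $Q_b$. Extend it to $f(a)$ and $f(b)$ by radii of $Q_a$ and $Q_b$, and call the result $\sigma_e$. The middle arcs lie in the disjoint sets $f(B_e)$, and they meet the balls $Q_v$ only in their endpoints. Distinct radii of a ball meet only at its center. So the $\sigma_e\subset f(N(e))$ form an embedded graph, which is $f(\hat T)$ for a nearby copy $\hat T$ of $T$.

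\emph{Step 2: cutting the edges.} Fix $e$, and let $s$ be given by Lemma \ref{lem:koebe} for $T'$. Cut each of the three geodesics making up $\sigma_e$ into consecutive segments of Poincar\'e length $s$, with the last one possibly shorter. This gives segments $\sigma_1,\dots,\sigma_M$, where $M\lesssim K$.

Let $U_i\subset f(N(e))$ be the Poincar\'e ball of radius $2s$ about the initial point of $\sigma_i$, taken in the domain in which $\sigma_i$ is geodesic. The centers are spaced $s$ apart along three geodesics, so each point lies in at most $15$ of the $U_i$. Let $d_i$ be the diameter of $\sigma_i$ in $|T'|$. Lemma \ref{lem:koebe} gives
\begin{equation}\label{eq:small}
d_i\leq\diam\,U_i\leq\delta/2,\qquad d_i^2\lesssim\area(U_i).
\end{equation}

Starting at one end of $\sigma_e$, group consecutive segments into \emph{pieces}, ending a piece as soon as the sum of its $d_i$ reaches $\delta/2$. Every piece has diameter at most $\delta$. Every piece has $\sum d_i\geq\delta/2$, except possibly the last, which contains the image $f(b_e)$ of an endpoint $b_e$ of $e$.

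\emph{Step 3: redrawing $T'$.} Apply Lemma \ref{lem:snap} to $T'$ and the graph whose edges are all the pieces. We obtain a nearby copy $\hat T'$ such that $I=I(f(\hat T),\hat T')$ satisfies
\begin{equation}\label{eq:entries}
I_{e,e'}\leq(2k+1)\cdot\#\{\text{pieces }\tau\subset\sigma_e:\ \tau\cap N(e')\neq\emptyset\}.
\end{equation}

\emph{Step 4: the norm.} Since $I$ is nonnegative, it suffices to bound $\|Iy\|$ for nonnegative $y$. Let $W_{e'}$ be the closure of $N_{1/5}(e')$. For a point $z\in|T'|$ and a piece $\tau$, define
\[\rho(z)=\sum_{e':\,z\in W_{e'}}y_{e'},\qquad y(\tau)=\sum_{e':\,\tau\cap N(e')\neq\emptyset}y_{e'}.\]
The sets $W_{e'}$ have bounded area and bounded overlap, so
\begin{equation}\label{eq:rho}
\rho(z)^2\lesssim\sum_{e':\,z\in W_{e'}}y_{e'}^2,\qquad\int\rho^2\lesssim\|y\|^2.
\end{equation}
We have $y(\tau)\leq\rho(z)$ for every $z$ within $\delta$ of $\tau$. In particular $y(\tau)\leq\rho_i:=\inf_{U_i}\rho$ whenever $\sigma_i\subset\tau$. Using \eqref{eq:entries}, Cauchy-Schwarz and \eqref{eq:small}, we find
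\begin{align*}
(Iy)_e\lesssim\sum_{\tau\subset\sigma_e}y(\tau)
&\leq\rho(f(b_e))+\frac2\delta\sum_{i=1}^Md_i\rho_i\\
&\lesssim\rho(f(b_e))+\sqrt M\Big(\sum_i\area(U_i)\rho_i^2\Big)^{1/2}
\lesssim\rho(f(b_e))+\sqrt K\Big(\int_{f(N(e))}\rho^2\Big)^{1/2}.
\end{align*}
Square this and sum over $e$. The sets $f(N(e))$ have bounded overlap, and each vertex is $b_e$ for at most $k$ edges. So by \eqref{eq:rho},
\begin{equation}\label{eq:almost}
\|Iy\|^2\lesssim K\|y\|^2+\sum_{e'}y_{e'}^2\cdot\#\{\text{vertices }v\text{ of }T:\ f(v)\in W_{e'}\}.
\end{equation}

To count these vertices, take a lipschitz function $\phi$ which equals $1$ on $W_{e'}$, is compactly supported in $N_{1/4}(e')$, and has $\EE(\phi)\lesssim1$. Then $u=\phi\circ f$ is compactly supported in the disk $f^{-1}(N_{1/4}(e'))$, equals $1$ on the connected set $f^{-1}(W_{e'})$, and has $\EE(u)\lesssim K$. By Lemma \ref{lem:capacity}(1) for $T$, the count in \eqref{eq:almost} is $\lesssim K$. Thus $\|Iy\|^2\lesssim K\|y\|^2$.
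\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Proposition \ref{prop:upper} to the Teichm\"uller map. By Lemma \ref{lem:nearby}, $f(\hat T)$ and $\hat T'$ represent the isotopy classes of $T$ and $T'$. Hence $\langle T,T'\rangle\lesssim\exp d_\TT(X_T,X_{T'})$. Together with Proposition \ref{prop:lower}, this proves (1). Part (2) is Proposition \ref{prop:dense}.
\end{proof}

\section{The quasiisometries}

\subsection{The graphs $\ET_r(S)$}

\begin{lemma}\label{lem:overlay}
Suppose that efficient triangulations $T,T'$ are drawn with $\|I(T,T')\|\leq\Lambda$. Then each edge has at most $\Lambda^2$ crossings, and each triangle of one triangulation contains at most $3k_0\Lambda^2$ vertices of the other.
\end{lemma}

\begin{proof}
The entries of $I$ are nonnegative integers. So the sum of a row or column is at most the sum of its squares, which is at most $\Lambda^2$. Now apply (E2) to the boundary of the triangle.
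\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:graphs}(1)]
Fix $T$. By Lemma \ref{lem:overlay}, a neighbor $T'$ can be drawn so that it meets each triangle of $T$ in a graph of bounded size. There are finitely many such patterns up to homeomorphism. A homeomorphism of a disk which fixes the boundary and at most one marked point is isotopic to the identity through such maps. So $T$ has finitely many neighbors.

By Theorem \ref{thm:main}(1), adjacent vertices have images at most $r+C$ apart. This gives the right-hand inequality.

For the left-hand one, let $d=d_\TT(X_T,X_{T'})$. Cut the Teichm\"uller geodesic from $X_T$ to $X_{T'}$ into at most $d/(r-3C)+1$ segments of length at most $r-3C$. By Theorem \ref{thm:main}(2), each interior division point is within $C$ of the image of an efficient triangulation. Consecutive triangulations have images at most $r-C$ apart, so they are equal or adjacent.
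\end{proof}

\subsection{Elementary moves}

A \emph{generalized triangulation} is an ideal triangulation of $\Sigma\setminus V$ for some finite nonempty set $V\supset P$, up to isotopy relative to $P$. It need not be simplicial. An \emph{elementary move} is a flip of an edge between two distinct triangles, the coning of a triangle from a new vertex, or the inverse of a coning. A \emph{simultaneous move} is a set of elementary moves, no two of which involve the same triangle. Let $\FF(S)$ be the locally finite graph of generalized triangulations and simultaneous moves.

A triangulation $T$ of $S$ gives a vertex $T^\bullet\in\FF(S)$, obtained by coning each punctured triangle from its puncture. Each $U\in\FF(S)$ has an equilateral surface $X_U\in\TT(S)$. Every elementary move is realized by a fixed piecewise linear map between two equilateral polygons which is an isometry on the boundary. Hence $U\mapsto X_U$ is lipschitz with a universal constant. For the same reason, $d_\TT(X_T,X_{T^\bullet})$ is universally bounded.

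The next lemma is an analogue of a result of Fossas-Parlier \cite{FP20} for simultaneous flips.

\begin{lemma}\label{lem:moves}
For each $\Lambda$ there is an $N$, independent of $S$, such that efficient triangulations with $\langle T,T'\rangle\leq\Lambda$ satisfy $d_{\FF(S)}(T^\bullet,T'^\bullet)\leq N$.
\end{lemma}

\begin{proof}
Draw $T$ and $T'$ with $\|I\|\leq\Lambda$. In the graph $T\cup T'$, make every crossing a vertex, and then add a vertex in the middle of every edge. Add the punctures as vertices, and complete the result to a generalized triangulation $U$ with the same vertex set. By Lemma \ref{lem:overlay}, each triangle of $T$ or $T'$ contains boundedly many vertices of $U$. By symmetry it suffices to bound the distance from $T^\bullet$ to $U$.

We can insert a vertex into an edge by coning an adjacent triangle and then flipping the edge. Color the edges of $T$ with five colors so that the sides of each triangle have different colors. Insertions along different edges of one color can be made simultaneously. So after boundedly many simultaneous moves, every edge of $T$ carries the same vertices as it does in $U$.

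Each triangle of $T$ now carries two generalized triangulations of bounded size which agree on its boundary. After coning to equalize the numbers of interior vertices, and an isotopy fixing the boundary and the puncture, they have the same vertices. They are then related by flips \cite{Hat91}. As in the previous proof, only finitely many pairs occur up to isotopy, so boundedly many moves suffice. We perform these moves in all triangles of $T$ at once.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:graphs}(2)]
Take $N$ from Lemma \ref{lem:moves} for $\Lambda=e^{4C}$. Let $\FF_0(S)$ be the full subgraph of $\FF(S)$ on the vertices within $N$ of some $T^\bullet$ with $T$ efficient. The map $U\mapsto X_U$ is equivariant and uniformly lipschitz, and its image is uniformly quasidense.

Every vertex of $\FF_0(S)$ is joined to some $T^\bullet$ by a path in $\FF_0(S)$ of length at most $N$. Every edge of $\ET_{4C}(S)$ also gives such a path. By part (1),
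\[d_{\FF_0(S)}(T^\bullet,T'^\bullet)\leq N\big(d_\TT(X_T,X_{T'})/C+1\big),\]
and the theorem follows.
\end{proof}

\section{Sharpness}

This section proves the two assertions of Theorem \ref{thm:sharp}.

\subsection{The multiplicative constant cannot be $1$}

Since $\mathcal G$ is unbounded, $a'\geq a$. Suppose that $a'=a$. We adapt the proof that translation lengths in a hyperbolic group are rational \cite{Del96}.

Let $\psi$ be pseudo-Anosov with dilatation $\lambda$, and fix a vertex $x\in\mathcal G$. Then
\[\tau:=\lim_{n\to\infty}d_{\mathcal G}(x,\psi^nx)/n=(\log\lambda)/a.\]
The axis of $\psi$ lies in a thick part of $\TT(S)$. By Minsky's stability theorem \cite{Min96}, a quasigeodesic with endpoints near the axis stays within a distance of the axis which does not depend on its length. So all geodesics of $\mathcal G$ from $x$ to the points $\psi^nx$ stay within a bounded distance of $\langle\psi\rangle x$. By local finiteness, their vertices lie in a set $\mathcal O$ consisting of finitely many, say $m$, orbits of $\langle\psi\rangle$.

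Consider the ratios $d_{\mathcal G}(y,\psi^jy)/|j|$ with $y\in\mathcal O$, $j\neq0$ and $d_{\mathcal G}(y,\psi^jy)\leq m$. Each is at least $\tau>0$, so they take finitely many values. Let $\tau_0\geq\tau$ be the least.

Any nontrivial path in $\mathcal O$ from $x$ to $\psi^nx$ has a subpath of length between $1$ and $m$ from some $y$ to some $\psi^jy$, by the pigeonhole principle. This subpath has length at least $\tau_0|j|$. Delete it and translate the rest of the path by $\psi^{-j}$, to obtain a shorter path in $\mathcal O$ from $x$ to $\psi^{n-j}x$. By induction on length, the original path has length at least $\tau_0|n|$. Hence $\tau=\tau_0$ is rational.

It follows that any two pseudo-Anosov dilatations on $S$ have a common power. To see that this is false, let $\alpha,\beta$ be curves which fill $S$, and let $q=i(\alpha,\beta)$. By Thurston's construction \cite{Thu88}, for $p\geq1$ the product of Dehn twists $t_\alpha^pt_\beta^{-1}$ is pseudo-Anosov, and its dilatation satisfies $\lambda_p+\lambda_p^{-1}=2+pq^2$. Thus $\lambda_p>1$ is a unit of the quadratic field $\mathbb Q(\sqrt{p(pq^2+4)})$. If $p$ is an odd prime not dividing $q^2+4$, this field differs from the one for $p=1$. A common power of $\lambda_1$ and $\lambda_p$ would then be a rational unit greater than $1$, which is impossible. \qed

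\subsection{The constants for $\AM(S)$}

A vertex of $\AM(S)$ is a complete clean marking together with an integer $D_\alpha\geq0$ for each base curve $\alpha$ \cite{Dur16}. An edge does one of three things: it flips a base curve with $D_\alpha=0$, it performs fewer than $e^{D_\alpha}$ twists or half-twists about one base curve $\alpha$, or it changes one $D_\alpha$ by $1$. In this subsection, constants may depend on $S$ and $\Phi$.

Let $\mu$ be a vertex with base curves $\alpha_1,\dots,\alpha_\xi$ and all $D_{\alpha_i}=0$, and let $X=\Phi(\mu)$. Let $t_1$ be the Dehn twist about $\alpha_1$, and let $t$ be the product of the twists about all the $\alpha_i$.

Raising $D_{\alpha_1}$, twisting, and lowering it again shows that $d_{\AM(S)}(\mu,t_1^n\mu)\leq2\log n+O(1)$. For a curve $\beta$ crossing $\alpha_1$, Minsky's inequality \cite[Lemma 5.1]{Min93} gives
\[n^2\leq i(\beta,t_1^n\beta)^2\leq\Ext_X(\beta)\,\Ext_X(t_1^n\beta)\leq\Ext_X(\beta)^2\,e^{2d_\TT(X,t_1^nX)}.\]
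So $d_\TT(X,t_1^nX)\geq\log n-O(1)$, and therefore $a'\geq1/2$.

Now take a geodesic in $\AM(S)$ from $\mu$ to $t^n\mu$. Its length $L$ is $O(\log n)$. Let $h_i$ be the largest value of $D_{\alpha_i}$ along it. Consider the projection of the underlying marking to the annular curve graph of $\alpha_i$. A flip moves it a bounded amount \cite[Lemma 2.5]{MM00}, a twist move about $\alpha_i$ moves it $O(e^{h_i})$, and the other edges do not move it. In total it moves $n-O(1)$. So $n=O(Le^{h_i})$, and $h_i\geq(1-o(1))\log n$.

The geodesic has at least $2h_i$ edges which change $D_{\alpha_i}$, and these edges are distinct for distinct $i$. Hence $L\geq(2\xi-o(1))\log n$. On the other hand, shearing disjoint annuli about the $\alpha_i$ realizes $t^n$ with dilatation $O(n^2)$, so $d_\TT(X,t^nX)\leq\log n+O(1)$. Therefore $a\leq1/(2\xi)$ and $a'/a\geq\xi$. \qed

\section{Appendix: Surfaces of infinite type}

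\subsection{The statement}

Two homeomorphisms between hyperbolic surfaces are \emph{boundedly homotopic} if they are joined by a homotopy whose tracks have bounded hyperbolic length. For quasiconformal maps, this holds exactly when they have lifts to $\DD$ which agree on $\partial\DD$.

Let $R$ be any noncompact Riemann surface covered by $\DD$. Its Teichm\"uller space $\TT(R)$ consists of the quasiconformal maps $f:R\to X$, where $f$ and $f'$ are identified if $f'f^{-1}$ is boundedly homotopic to a conformal map. The distance is half the logarithm of the least dilatation in the bounded homotopy class of $f'f^{-1}$. The case $R=\DD$ is the universal Teichm\"uller space.

A \emph{marked triangulation} of $R$ is a pair $\mathbf T=(T,f)$, where $T$ is a $k$-efficient triangulation as in the open case and $f:R\to X_T$ is quasiconformal. It determines a point $X_{\mathbf T}\in\TT(R)$. Set
\[\langle\mathbf T,\mathbf T'\rangle=\inf\|I(h(T),T')\|,\]
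over all homeomorphisms $h:X_T\to X_{T'}$ which are boundedly homotopic to $f'f^{-1}$ and make $h(T)$ transverse to $T'$.

\begin{theorem}\label{thm:infinite}
For each $k\geq k_0$ there is a $C'$, depending only on $k$, such that for every $R$ the points $X_{\mathbf T}$ are $C'$-dense in $\TT(R)$ and
\[\big|\,d_\TT(X_{\mathbf T},X_{\mathbf T'})-\log\langle\mathbf T,\mathbf T'\rangle\,\big|\leq C'.\]
\end{theorem}

As $\TT(R)$ is a geodesic space, the inequalities of Theorem \ref{thm:graphs}(1) follow as before, with $C'$ in place of $C$. We do not claim local finiteness here.

\subsection{The proof}

Density is the open case of Proposition \ref{prop:dense}.

By the Schwarz lemma applied to the charts, the $1/10$-neighborhood of a triangle lifts to a set of hyperbolic diameter $\lesssim1$ in $\DD$. So the homotopies of Lemma \ref{lem:push} are bounded, and the homeomorphisms of Lemma \ref{lem:nearby} are boundedly homotopic to the identity. Applying Proposition \ref{prop:upper} to an extremal map in the class of $F=f'f^{-1}$ gives $\langle\mathbf T,\mathbf T'\rangle\lesssim\exp d_\TT(X_{\mathbf T},X_{\mathbf T'})$.

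For the converse, let $h$ be as in the definition, with $\Lambda=\|I(h(T),T')\|<\infty$. We have $\Lambda\geq1$, because the 1-skeleton of $h(T)$ cannot lie in one triangle of $T'$. We must find a map in the class of $F$ with dilatation $\lesssim\Lambda^2$.

\emph{Reduction to finite type.} Write $X_T=\DD/\Gamma$, and let $\tilde F$ be a lift of $F$, with boundary values $\varphi$. Exhaust $\Gamma$ by an increasing sequence of finitely generated subgroups $\Gamma_n$. Let $X_n=\DD/\Gamma_n$, and let $Y_n$ be the corresponding cover of $X_{T'}$.

The ideal boundary of $X_n$ is a finite union of circles. Choose a finite subset $Z_n$ of it, with at least four points on each circle, whose preimage together with the limit set of $\Gamma_n$ is $1/n$-dense in $\partial\DD$. Let $\hat X_n$ be the double of $X_n$ along its ideal boundary, punctured at $Z_n$. If the ideal boundary is empty, let $\hat X_n=X_n$. Define $\hat Y_n$ in the same way from $\varphi(Z_n)$.

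These are surfaces of finite type, and $F$ induces a quasiconformal map between them. Let $K_n$ be the dilatation of the Teichm\"uller map in its class. By Teichm\"uller's theorem for bordered surfaces with distinguished boundary points \cite{Abi80}, this map is the double of a map $X_n\to Y_n$ homotopic to the lift of $F$ relative to $Z_n$. We thus obtain a $K_n$-quasiconformal map $F_n$ of $\DD$ which conjugates $\Gamma_n$ as $\tilde F$ does, and which agrees with $\varphi$ on a $1/n$-dense subset of $\partial\DD$.

Suppose that $K_n\lesssim\Lambda^2$ for all $n$. Then a subsequence of the $F_n$ converges to a $\Gamma$-equivariant map with boundary values $\varphi$ and dilatation $\lesssim\Lambda^2$, as required. It remains to bound $K_n$.

\emph{Lifting the matrix.} Lift $h(T)$ and $T'$ to $Y_n$, and let $I_n$ be their intersection matrix. We claim that $\|I_n\|\leq\Lambda$. Given nonnegative vectors $\tilde x,\tilde y$ on the lifted edges, let $x_e$ and $y_{e'}$ be their $\ell^2$ norms over the lifts of $e$ and of $e'$. Each crossing of $h(e)$ with $e'$ matches the lifts of $e$ bijectively with the lifts of $e'$. By Cauchy-Schwarz, its lifts contribute at most $x_ey_{e'}$ to $\tilde x^{\mathsf T}I_n\tilde y$. So
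\[\tilde x^{\mathsf T}I_n\tilde y\leq x^{\mathsf T}I(h(T),T')\,y\leq\Lambda\|\tilde x\|\|\tilde y\|.\]

\emph{Bounding $K_n$.} We repeat the proof of Proposition \ref{prop:lower} on $\hat X_n$ and $\hat Y_n$, using the lifted triangulations on both halves. The lift of $h$ extends by $\varphi$ to the ideal boundary, and we use its double to identify the two surfaces.

Each level circle $\alpha_t\subset\hat X_n$ is analytic, so it meets the ideal boundary in finitely many points. Push each of its remaining components to the 1-skeleton by Lemma \ref{lem:push}. The homotopy is bounded in the hyperbolic metric of each half, so it extends by the identity over the ideal boundary. The result is a closed curve homotopic to $\alpha$, with the same points on the ideal boundary as $\alpha_t$. Do the same for $\beta_{t'}\subset\hat Y_n$.

For fixed $t$, only finitely many of the disjoint circles $\beta_{t'}$ pass through these boundary points. So for almost every $(t,t')$ the two pushed curves meet only at crossings of edges, and
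\[i(\alpha,\beta)\leq n(t)^{\mathsf T}(I_n\oplus I_n)\,n'(t'),\]
with a single copy of $I_n$ if there is no ideal boundary. The bounds on the averages $w$ and $w'$ are unchanged, since they use only the conformal invariance of energy. Hence
\[i(\alpha,\beta)\leq3c^2\Lambda\sqrt{\Ext_{\hat X_n}(\alpha)\Ext_{\hat Y_n}(\beta)},\]
and Lemma \ref{lem:duality} gives $K_n\lesssim\Lambda^2$. If $\hat X_n$ is a thrice-punctured sphere, then $K_n=1$ and the bound is trivial. \qed

\end{document}
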